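\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bo}{\partial M}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\DF}{\Delta_{\mathcal F}}
\newcommand{\NF}{\nabla_{\mathcal F}}
\newcommand{\Mi}{M^{\mathrm{int}}}
\DeclareMathOperator{\tr}{tr}

\title[Boundary area rigidity]{Boundary area rigidity and a sharp stability estimate for minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Consider a Riemannian metric $g$ on a compact manifold $M$ with boundary, $\dim M=n\ge3$, and a minimal surface $\Sigma\subset M$ spanning a closed curve $\Gamma\subset\bo$. Its area $A_g(\Gamma)$ does not change if we pull $g$ back by a diffeomorphism that fixes $\bo$ pointwise. The \textit{boundary area rigidity problem} asks whether these areas determine $g$ up to such a diffeomorphism. The linearization of $g\mapsto A_g$ is the transform
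\begin{equation}\label{R}
Rf(\Gamma)=\frac12\int_\Sigma \tr_\Sigma f\,\d A
\end{equation}
of symmetric 2-tensor fields. It annihilates the \textit{potential fields} $dv=\frac12\mathcal L_vg$, where $v|_{\bo}=0$.

Alexakis, Balehowsky and Nachman \cite{ABN} proved uniqueness for three dimensional balls that are swept out by minimal discs in all directions and are either close to Euclidean or thin. In this paper we solve the problem without any smallness assumption, for metrics whose minimal surfaces form a \textit{simple family}. If $n=3$, we need nothing else besides convexity of the boundary. If $n\ge4$, we also need a function that is strictly subharmonic on minimal surfaces. For all these metrics we then prove a sharp stability estimate for \eqref{R} on a finite dimensional family of curves, and H\"older stability for the nonlinear problem.

The problem is the two dimensional analog of Michel's boundary rigidity problem \cite{Michel}, with areas in place of lengths. It also arises in the AdS/CFT correspondence. There the areas represent entanglement entropies of the boundary theory \cite{RT}, and one wants to recover the bulk metric from them, see \cite{BCFK}.

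\section{Main Results}
All metrics are smooth, and $M$ is diffeomorphic to a closed ball in $\R^n$. Let $G$ be the bundle of oriented 2-planes in $TM$. The \textit{Gauss lift} of an oriented surface $\Sigma$ is $\{(x,T_x\Sigma);\ x\in\Sigma\}\subset G$. A minimal surface is \textit{nondegenerate} if its Jacobi operator has no Dirichlet kernel. A function is \textit{strictly 2-convex} if its Hessian has positive trace on every 2-plane. Such a function is strictly subharmonic on every minimal surface.

\begin{definition}\label{def}
Let $Z$ be a manifold of dimension $3(n-2)$, and let $\kappa:G\to Z$ be a submersion, smooth up to the boundary, that restricts to an immersion on each $G_x$. We call $\kappa$ a simple family for $g$ if the following holds.
\begin{enumerate}
\item[(a)] Each nonempty fiber $\kappa^{-1}(z)$ is either a single plane tangent to $\bo$, or the Gauss lift of a compact, connected, embedded, nondegenerate minimal surface $\Sigma_z$ that meets $\bo$ transversally along $\Gamma_z=\partial\Sigma_z\ne\emptyset$.
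\item[(b)] For any two interior points $x\neq y$, some $\Sigma_z$ contains $x$ but not $y$.
\end{enumerate}
We call $(g,\kappa)$ area-simple if, in addition,
\begin{enumerate}
\item[(c)] $\bo$ is strictly convex and, in case $n\ge4$, there is a strictly 2-convex function on $M$ without critical points.
\end{enumerate}
\end{definition}

By (a), every interior plane is tangent to exactly one surface of the family, just as every direction is tangent to exactly one geodesic. This is a solution of a foliated Plateau problem in the sense of Gromov \cite{Gromov}. Euclidean and hyperbolic balls, with their totally geodesic planes, are area-simple. So are all nearby metrics, as one sees by perturbing the planes in a larger ball. The definition itself imposes no bound on the curvature or on the size of $M$.

By nondegeneracy, each curve $\Gamma\subset\bo$ close to $\Gamma_z$ bounds a unique minimal surface close to $\Sigma_z$, and the same is true for metrics close to $g$. This is the surface used in $A_g(\Gamma)$ and in \eqref{R}. When these surfaces are minimizing, $A_g$ is the least area function.

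One approach to the problem reduces it to the Calder\'on problem on each minimal surface. It is used in \cite{ABN}, and by C\^arstea, Liimatainen and Tzou \cite{CLT}, who recover the geometry of one minimal surface from the areas of all nearby ones. It needs the second and, in \cite{CLT}, higher variations of $A_g$ in infinitely many directions. A second approach is microlocal. Busch, Liimatainen, Salo and Tzou \cite{BLST} invert the scalar version of \eqref{R} on finite dimensional families of minimal hypersurfaces, and obtain H\"older stability for conformal perturbations of analytic metrics. Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS} study the case $n=3$ through foliated Plateau problems and the associated Radon transform, with families of optimal dimension. To our knowledge, the full metric has not been determined before without a closeness or thinness assumption.

\begin{theorem}\label{thm_1}
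Let $(g,\kappa)$ and $(\tilde g,\tilde\kappa)$ be area-simple, with the same oriented boundary curves $\Gamma_z$, $z\in Z$. Assume that $g=\tilde g$ on $T\bo$, and that $A_g$ and $A_{\tilde g}$ have the same first variation at each $\Gamma_z$. Then $g=\Psi^*\tilde g$ for a diffeomorphism $\Psi$ of $M$ that fixes $\bo$ pointwise.
\end{theorem}

In particular, the conclusion holds if $A_g=A_{\tilde g}$ near the curves $\Gamma_z$. The first variation amounts to the tangent planes of $\Sigma_z$ along $\Gamma_z$, so the data we use are the analog of the scattering relation.

We turn to stability. Let $K\subset\Mi$ be a compact domain with smooth boundary such that $M\setminus K$ is connected. We extend tensors $f\in L^2(K)$ by zero, and write $f^s$ for the projection of $f$ onto the orthogonal complement of $dH^1_0(K)$, i.e., for its solenoidal part.

\begin{theorem}\label{thm_2}
Let $(g,\kappa)$ be area-simple. Set $\sigma=1$ if $n\ge4$, and $\sigma=2$ if $n=3$. There is a smooth family of curves in $\bo$, parametrized by a compact finite dimensional manifold with corners $S$, so that
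\begin{equation}\label{sharp}
C^{-1}\|Rf\|_{H^1(S)}\le\|f^s\|_{L^2(K)}\le C\|Rf\|_{H^\sigma(S)},\quad\forall f\in L^2(K).
\end{equation}
\end{theorem}

No injectivity, analyticity or genericity is assumed here. For $n\ge4$ the estimate is two-sided. For $n=3$ the exponent $\sigma=2$ cannot be lowered, see Remark~\ref{rem}.

\begin{corollary}\label{cor_1}
Let $(g,\kappa)$ be area-simple. There is a family $S$ as above with the following property. For each $\mu\in(0,1)$ there are $l$, $\eps>0$ and $C$ so that if $\tilde g=g$ outside $K$ and $\|\tilde g-g\|_{C^l}\le\eps$, then
\[
\|\psi^*\tilde g-g\|_{C^2(M)}\le C\|A_{\tilde g}-A_g\|_{L^\infty(S)}^\mu
\]
for a diffeomorphism $\psi$ that fixes $\bo$ pointwise.
\end{corollary}

The two stability results concern perturbations supported in the interior, and the dimension of $S$ is not explicit. We make no claim about minimal submanifolds of dimension greater than two.

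Our starting point is an idea of Stefanov \cite{S}. He used Korn's inequality to control the gauge in tensor tomography without losing a derivative, which gives an estimate that survives perturbations. His argument enters Theorem~\ref{thm_2} and Corollary~\ref{cor_1} directly, see \eqref{Korn}. For Theorem~\ref{thm_1} we prove an analog of Korn's inequality for minimal surfaces. The classical inequality says that the derivative of $\langle v,\dot\gamma\rangle$ along all geodesics $\gamma$ controls all first derivatives of $v$. Inequality \eqref{KC} below says that the Laplacian along the surfaces $\Sigma_z$ controls all second $x$ derivatives of a function on $G$, uniformly in an exponential weight.

We borrow several other ideas. The use of holomorphic dependence on a complex null direction is familiar from Eskin's work \cite{Eskin}. The continuation of an isometry across convex hypersurfaces follows the scheme of \cite{SUV}. The use of Runge approximation to verify Guillemin's Bolker condition \cite{Gu} is as in \cite{BLST}, and the passage to H\"older stability is as in \cite{SU}.

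\section{Proofs.}
\subsection{The minimal surface equation and its symbol}
Fix a $g$-orthonormal frame $E(x)$. It identifies each $G_x$ with the Grassmannian $Q$ of oriented planes in $\R^n$, and we write points of $G$ as $(x,P)$. Let $\d P$ be the invariant probability measure on $Q$, and let $\Pi$, $\Pi^\perp$ be the orthogonal projections onto $P$, $P^\perp$. Then
\begin{equation}\label{av}
\int_Q\Pi^\perp\,\d P=\frac{n-2}{n}\,\mathrm{Id}.
\end{equation}
The fibers of $\kappa$ form a foliation $\mathcal F$ whose tangent plane at $(x,P)$ projects isomorphically onto $P$. Let $\NF$ and $\DF$ be the gradient and the Laplacian along the leaves, for the metric induced by $g$. They act componentwise in coordinates. In the equations below, $O(a,b,\dots)$ denotes a linear combination of the components of $a,b,\dots$ with coefficients smooth in $(x,P)$.

Suppose that $(x,P)\mapsto y=x+u(x,P)$ immerses each leaf as a minimal surface for $h=g+f$, where $u$, $\NF u$ and $f$ are small. The mean curvature vector of the image is the $h$-normal part of
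\[
\gamma^{ab}\big(\partial_a\partial_by+\mathcal C_h(y)(\partial_ay,\partial_by)\big),
\]
where $\gamma$ is the induced metric and $\mathcal C_h$ are the Christoffel symbols. This is affine in $\partial_a\partial_bu$ and $\partial h(y)$, with coefficients that depend smoothly on $u$, $\NF u$ and $h(y)$, and it vanishes for $u=0$, $f=0$. Also $h(y)=h(x)+O(u)$, and similarly for $\partial h$. Therefore
\begin{equation}\label{mse}
\Pi^\perp\DF u=F(\partial)f+O(u,\NF u,f),
\end{equation}
where, in an orthonormal frame,
\[
F(\zeta)f=\Pi^\perp\Big(\frac12\tr(\Pi f)\,\zeta-f\Pi\zeta\Big).
\]
We write the linearized equation for a normal field $w$ as $\mathcal Jw=\mathcal Ef$. Here $\mathcal Jw=\DF w+O(w,\NF w)$ is the Jacobi operator, and $\mathcal Ef=F(\partial)f+O(f)$.

The terms of $\DF$ with two $x$ derivatives form the operator $p(\partial)$, where $p(\zeta)=\zeta\cdot\Pi\zeta$ in an orthonormal frame. We extend the dot product bilinearly to $\Cx^n$. A direct computation gives
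\begin{equation}\label{gauge}
F(\zeta)(\zeta\otimes v+v\otimes\zeta)=-p(\zeta)\,\Pi^\perp v.
\end{equation}

An oriented plane is spanned by $\operatorname{Re}\theta$ and $\operatorname{Im}\theta$ for a null vector $\theta\in\Cx^n$, unique up to a factor. This makes $Q$ a complex quadric. It is covered by the rotations of the chart
\begin{equation}\label{chart}
\theta(q)=\big(1-q\cdot q,\ i(1+q\cdot q),\ 2q\big),\quad q\in\Cx^{n-2}.
\end{equation}
In this chart,
\[
p(\zeta)=2|\theta|^{-2}\ell(q)\,\tilde\ell(\bar q),\qquad \ell=\theta\cdot\zeta,\quad\tilde\ell=\bar\theta\cdot\zeta.
\]
If $\zeta_1^2+\zeta_2^2\ne0$, then $\ell$ and $\tilde\ell$ have degree exactly two in $q_1$ and $\bar q_1$, respectively, with constant leading coefficients. For a given $\zeta\neq0$, this holds for a dense set of rotations.

We will use the following standard estimate twice. On an oriented Riemannian surface, let $\bar\partial=\frac12(e_1+ie_2)$, where $e_1,e_2$ is an oriented orthonormal frame. For real $\psi$ and compactly supported $v$,
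\begin{equation}\label{dbar}
\int\Delta\psi\,|v|^2e^{2\psi}\,\d A\le2\int|\bar\partial v|^2e^{2\psi}\,\d A.
\end{equation}
Indeed, with $u=e^\psi v$, integration by parts gives $\|\bar\partial u-u\bar\partial\psi\|^2-\|\partial u+u\partial\psi\|^2=\frac12\int\Delta\psi\,|u|^2\,\d A$.

\begin{lemma}\label{symbol}
Let $\zeta\in\Cx^n\setminus0$, let $f$ be a complex symmetric matrix, and let $w:Q\to\Cx^n$.

(a) If $w\in C^4$ and $p(\zeta)w=F(\zeta)f$ on $Q$, then $f=\zeta\otimes v+v\otimes\zeta$ and $w=-\Pi^\perp v$ for some $v\in\Cx^n$.

(b) For every integer $m\geq0$ and smooth $w$,
\[
|\zeta|^2\|w\|_{H^m(Q)}\le C_m\|p(\zeta)w\|_{H^{m+8}(Q)}.
\]

(c) Let $m_0=n+11$. If $w$ is smooth and $\int w\,\d P=0$, then
\[
|\zeta|\,|f|\le C\|p(\zeta)w-F(\zeta)f\|_{H^{m_0}(Q)}.
\]
The constants do not depend on $\zeta$.
\end{lemma}

\begin{proof}
(a) Let first $n=3$, and let $\nu$ be the unit normal of $P$. Then
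\begin{equation}\label{F3}
\nu\cdot F(\zeta)f=\tfrac12(\zeta\cdot\nu)\big(\tr f+f(\nu,\nu)\big)-f(\zeta,\nu).
\end{equation}
Rotate so that $\zeta_1^2+\zeta_2^2\ne0$. Now $q$ is a stereographic coordinate of $\nu$, and $|\theta|^2=2(1+|q|^2)^2$. The product of \eqref{F3} and $(1+|q|^2)^3$ is a polynomial $H(q,\bar q)$ of degree at most three in each variable, and
\[
H=\ell(q)\,\tilde\ell(\bar q)\,(1+|q|^2)\,\nu\cdot w.
\]
At a root of $\ell$ of multiplicity $j$ we get $\partial_q^i\partial_{\bar q}^kH=0$ for $i<j$, $k\le3$. Hence $\ell$ divides $H$ as a polynomial in two independent variables. So does $\tilde\ell$, and the two are coprime. The quotient $H/(\ell\tilde\ell)$ has degree at most one in each variable, which means that $\nu\cdot w$ is an affine function of $\nu$. It is odd by \eqref{F3}, so $\nu\cdot w=-\nu\cdot v$ for some $v$.

By \eqref{gauge}, $f'=f-\zeta\otimes v-v\otimes\zeta$ satisfies $F(\zeta)f'=0$, that is,
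\[
(\zeta\cdot\nu)\big(|\nu|^2\tr f'+f'(\nu,\nu)\big)=2|\nu|^2f'(\zeta,\nu),\quad\nu\in\R^3.
\]
The irreducible polynomial $|\nu|^2$ must divide $f'(\nu,\nu)$. Thus $f'=\alpha\,\mathrm{Id}$, and the identity becomes $4\alpha=2\alpha$. So $f'=0$.

For general $n$, let $a\in\Cx^n$ and $a\cdot\zeta=0$. Choose a real three dimensional subspace $V$ that contains $\operatorname{Re}a$ and $\operatorname{Im}a$, with $\zeta|_V\ne0$. For $P\subset V$, the $V$ component of our equation is the three dimensional equation for $f|_V$ and $\zeta|_V$. Therefore $f(a,a)=0$. A quadratic form that vanishes on $\zeta^\perp$ is divisible by $\zeta$, and \eqref{gauge} then gives $w$.

(b) The Fourier transform on $\Cx$ turns multiplication by $q$ into a multiple of $\bar\partial$. Apply \eqref{dbar} to the Schwartz function $\hat v(\xi)$, with $\psi=\frac j2\log(1+|\xi|^2)$ and $\Delta\psi=2j(1+|\xi|^2)^{-2}$. After a translation, we get
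\[
\|v\|_{H^{j-2}(\Cx)}\le C\|(q-a)v\|_{H^j(\Cx)},\qquad v\in C_0^\infty(\Cx),\quad j=2,4,
\]
uniformly in $a\in\Cx$.

By homogeneity and compactness, we may let $\zeta$ vary near a fixed unit vector. Cover $Q$ by finitely many charts \eqref{chart} in which $\zeta_1^2+\zeta_2^2\neq0$, and let $v$ be compactly supported in one of them. Factor $\ell$ as a polynomial in $q_1$, use the last estimate twice, and integrate in the remaining variables. This gives $\|v\|_{L^2}\le C\|\ell v\|_{H^4}$. The derivatives $\partial_{\bar q}^\alpha$ commute with $\ell$, and by Plancherel's theorem
\begin{equation}\label{ellq}
\|v\|_{H^m}\le C\sum_{|\alpha|\le m}\|\partial_{\bar q}^\alpha v\|_{L^2}.
\end{equation}
Hence $\|v\|_{H^m}\le C\|\ell v\|_{H^{m+4}}$. The same holds for $\tilde\ell$ by conjugation, and a partition of unity gives (b).

(c) Suppose not. Then there are $\zeta_j,f_j,w_j$ with $|\zeta_j|=|f_j|=1$ for which the right-hand side tends to $0$. By (b), $w_j$ is bounded in $H^{n+3}(Q)$, which embeds compactly in $C^4(Q)$. A limit point satisfies the hypothesis of (a), with $|f|=1$ and $\int w\,\d P=0$. By \eqref{av} we get $v=0$, so $f=0$, a contradiction.
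\end{proof}

\subsection{A Korn type inequality and unique continuation}
A \textit{barrier} at $x_0\in M$ is a strictly 2-convex function $\phi$, defined near $x_0$, with $\phi(x_0)=0$ and $\d\phi(x_0)\ne0$. If $x_0\in\bo$, we extend $g$ and $\kappa$ smoothly across $\bo$ and require that $M=\{\phi\le0\}$ near $x_0$. No property of the extended fibers outside $M$ will be used.

If the Hessian of $\phi$ at $x_0$ has positive trace only on the planes in $\ker\d\phi(x_0)$, then $e^{\lambda\phi}-1$ is strictly 2-convex near $x_0$ for $\lambda\gg1$. In particular, $\phi_0=e^{-\lambda\operatorname{dist}(\cdot,\bo)}-1$ is a barrier at every boundary point.

\begin{proposition}\label{pr_1}
Let $\phi$ be a barrier at $x_0$. Let $w(x,P)\in\R^n$ and the real symmetric tensor $f(x)$ be smooth for $x$ near $x_0$, and let them vanish where $\phi\ge0$. Assume that over $M$,
\begin{equation}\label{sys}
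\DF w=BF(\partial)f+O(w,\NF w,f),\qquad\int_Qw\,\d P=0,
\end{equation}
where $B(x,P)$ is a smooth matrix with $B(x_0,\cdot)=\mathrm{Id}$. Then $w=0$ and $f=0$ for $x$ near $x_0$.
\end{proposition}

\begin{proof}
Subtract a small multiple of $|x-x_0|^2$ from $\phi$, and then choose coordinates in which $x_0=0$, $E(0)=\mathrm{Id}$, and the new $\phi$ is linear. The form of \eqref{sys} is preserved. The function $\phi$ is still strictly 2-convex, and $\phi\le-c|x|^2$ on the supports of $w$ and $f$. For $\tau\ge1$ set
\[
\|w\|_{s,m}=\big\|(\tau^2+|D_x|^2)^{s/2}e^{\tau\phi}w\big\|_{L^2(\R^n;\,H^m(Q))}.
\]
We omit $m$ for functions of $x$ alone. In Steps 1--3, $w$ and $f$ are arbitrary real smooth functions supported over $M\cap\{|x|\le r\}$, and $\tau$ is large. The constants are independent of $\tau$ and of small $r$.

\textit{Step 1.} In a chart \eqref{chart}, let $X$ be the complex vector field tangent to the leaves that projects to $E(x)\theta(q)$. Then
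\[
X=E(x)\theta(q)\cdot\partial_x+Y,
\]
where $Y$ differentiates only in $q,\bar q$. On each leaf, $X$ is a nonvanishing multiple of $\bar\partial$, and $\DF\phi>0$. Apply \eqref{dbar} with $\psi=\tau\phi$ on each leaf, and integrate over $Z$. For $v$ supported in a fixed compact part of the chart, we get $\sqrt\tau\|v\|_{0,0}\le C\|Xv\|_{0,0}$.

Since $\theta$ is holomorphic, $[X,\partial_{\bar q}^\alpha]=[Y,\partial_{\bar q}^\alpha]$. This operator has order at most $|\alpha|$ and contains no $x$ derivatives. We apply the last estimate to $\partial_{\bar q}^\alpha v$, use \eqref{ellq}, and absorb the commutators. This gives
\[
\sqrt\tau\,\|v\|_{0,m}\le C_m\|Xv\|_{0,m}.
\]
Take $v=\chi w$ and $v=\chi\bar Xw$, and sum over a partition of unity $\{\chi\}$ on $Q$. We have $X\bar Xw=\frac12|\theta|^2\DF w+O(\NF w)$. Since $w$ is real, $\bar Xw$ controls $\NF w$. After absorbing the lower order terms, we obtain
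\begin{equation}\label{C1}
\tau\|w\|_{0,m}+\sqrt\tau\,\|\NF w\|_{0,m}\le C_m\|\DF w\|_{0,m}.
\end{equation}

\textit{Step 2.} We prove the Korn type inequality
\begin{equation}\label{KC}
\|w\|_{2,m}\le C_m\|\DF w\|_{0,m+40}.
\end{equation}
The principal symbol of $e^{\tau\phi}p(\partial)e^{-\tau\phi}$ at $(x,\xi)$ is multiplication by $a=-p(\zeta)$, where $\zeta=E(x)^T(\xi+i\tau\,\d\phi)$. We regard it as an operator on the Hilbert space $H^{m+8}(Q)$. By Lemma~\ref{symbol}(b), the quadratic form
\[
\|au\|^2_{H^{m+8}(Q)}-c\,(\tau^2+|\xi|^2)^2\|u\|^2_{H^m(Q)}
\]
is nonnegative for some $c>0$. It defines an operator valued symbol of order four in $(\xi,\tau)$. The sharp G\aa rding inequality says that the quantization of such a nonnegative symbol is bounded below by $-C(\tau^2+|D_x|^2)^{3/2}$; see \cite[Theorem~18.6.14]{H}, with the metric $|\d x|^2+|\d\xi|^2/(\tau^2+|\xi|^2)$. Thus
\[
\|w\|_{2,m}\le C\|p(\partial)w\|_{0,m+8}+C\|w\|_{3/2,m+8}.
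\]
The operator $\DF-p(\partial)$ has order two and contains at most one $x$ derivative. Therefore
\[
\|w\|_{2,m}\le C\|\DF w\|_{0,m+8}+C\|w\|_{3/2,m+10}.
\]
By interpolation, $\|w\|_{3/2,m+10}\le C\|w\|_{2,m}^{3/4}\|w\|_{0,m+40}^{1/4}$. Together with \eqref{C1}, this proves \eqref{KC}.

\textit{Step 3.} Assume now that $\int w\,\d P=0$, and set $e=\DF w-BF(\partial)f$ and $m_1=m_0+42$. Since $f$ does not depend on $P$,
\begin{equation}\label{C2}
\|\DF w\|_{0,m_1}\le\|e\|_{0,m_1}+C\|f\|_1.
\end{equation}
This is why the loss of $P$ derivatives in \eqref{KC} is harmless. Freeze the coefficients of $p(\partial)$ and $BF(\partial)$ at $x=0$. Plancherel's theorem and Lemma~\ref{symbol}(c) give
\[
\|f\|_1\le C\|e\|_{0,m_0}+C(r+\tau^{-1})\big(\|w\|_{2,m_0+2}+\|f\|_1\big).
\]
By \eqref{KC} and \eqref{C2}, the last term can be absorbed if $r$ is small and $\tau$ is large. So $\|f\|_1\le C\|e\|_{0,m_1}$. Using \eqref{C1} and \eqref{C2} once more, we get
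\begin{equation}\label{C3}
\sqrt\tau\,\big(\|f\|_0+\|w\|_{0,m_1}+\|\NF w\|_{0,m_1}\big)\le C\|e\|_{0,m_1}.
\end{equation}

\textit{Step 4.} Let $w,f$ solve \eqref{sys}. Apply \eqref{C3} to $\beta w$ and $\beta f$, where the cutoff $\beta(x)$ is supported in $|x|\le r$ and equals $1$ for $|x|\le r/2$. The terms $O(\cdot)$ in \eqref{sys} are absorbed for large $\tau$. The terms with derivatives of $\beta$ are supported where $\phi\le-cr^2/4$. Hence
\[
\|\beta f\|_0+\|\beta w\|_{0,0}\le Ce^{-\tau cr^2/4}.
\]
Letting $\tau\to\infty$, we see that $\beta f$ and $\beta w$ vanish where $\phi>-cr^2/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_1}}
Call a local diffeomorphism $\Psi$ an \textit{equivalence} if $\Psi^*\tilde g=g$ and $\tilde\kappa\circ\d\Psi=\kappa$. We begin with a local statement.

\begin{proposition}\label{pr_2}
Let $\phi$ be a barrier at $x_0$. Let $\tilde g$ and $\tilde\kappa$ be defined over a neighborhood of $x_0$, and let the fibers of $\tilde\kappa$ over $\Mi$ be Gauss lifts of $\tilde g$-minimal surfaces. Assume that $(\tilde g,\tilde\kappa)=(g,\kappa)$ where $\phi\ge0$. Then there is an equivalence near $x_0$ that is the identity where $\phi\ge0$.
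\end{proposition}

\begin{proof}
For $x,y$ near $x_0$ and $P\in Q$, consider the equation
\begin{equation}\label{W}
\tilde\kappa(y+W,P')=\kappa(x,P)
\end{equation}
for a small $W\in P^\perp\subset T_xM$ and a plane $P'$ near $P$. The space $P^\perp\times T_PQ$ is a complement of $\ker\d\kappa$. By the implicit function theorem and the compactness of $Q$, there is a unique smooth solution $W(x,y,P)$, $P'(x,y,P)$. We have $W=0$ if $y=x$ and $\phi(x)\ge0$. Also $\partial_yW=-\Pi^\perp$ at $x=y=x_0$. By \eqref{av}, the equation
\[
\int_QW(x,\Psi(x),P)\,\d P=0
\]
therefore defines a smooth map $\Psi$ near $x_0$. It is the identity where $\phi\ge0$, and hence it is a local diffeomorphism.

Set $w(x,P)=W(x,\Psi(x),P)$ and $f=\Psi^*\tilde g-g$. Both vanish where $\phi\ge0$. By Taylor's formula,
\[
\Psi^{-1}(\Psi(x)+w)=x+B_1w,\qquad B_1(x_0,\cdot)=\mathrm{Id},
\]
with $B_1$ smooth. If $x_0\in\bo$, the point $\Psi(x)+w$ lies in $M$ whenever $x$ does, because it agrees with $x$ to infinite order at $\bo$. So in all cases $u=B_1w$ maps the leaves to $(g+f)$-minimal surfaces, and \eqref{mse} holds. Since $\Pi w=0$, we have $\Pi\DF w=O(w,\NF w)$. Adding this to \eqref{mse}, we get \eqref{sys} with $B=(\Pi^\perp B_1+\Pi)^{-1}$.

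By Proposition~\ref{pr_1}, $f=0$ and $w=0$ near $x_0$. Then $(x,P)\mapsto(\Psi(x),P')$ maps fibers of $\kappa$ to fibers of $\tilde\kappa$. These are Gauss lifts, so $P'=\d\Psi(P)$.
\end{proof}

The next lemma provides the barriers. We prove it at the end of this subsection.

\begin{lemma}\label{barrier}
Let $(g,\kappa)$ be area-simple, and let $D\subset\Mi$ be compact and nonempty. Then there are $x_0\in D$ and a barrier $\phi$ at $x_0$ so that $\phi\le0$ on $D$ near $x_0$.
\end{lemma}

\textit{The jets at the boundary.} After pulling back $(\tilde g,\tilde\kappa)$ by a diffeomorphism that fixes $\bo$, we may assume that the two metrics have the same boundary normal coordinates $(x',x^n)$. Then $f=\tilde g-g$ satisfies $f_{in}=0$ near $\bo$, and $f=0$ on $\bo$.

The first variation of $A_g$ at $\Gamma_z$ in the direction of a field $V$ tangent to $\bo$ is $\int_{\Gamma_z}\langle\mathbf n,V\rangle$, where $\mathbf n$ is the outer unit conormal of $\Sigma_z$. It determines the tangential part of $\mathbf n$, and therefore $\mathbf n$. So $\Sigma_z$ and $\tilde\Sigma_z$ have the same oriented tangent planes along $\Gamma_z$. This means that $\kappa=\tilde\kappa$ over $\bo$ on the planes transversal to $\bo$, and by continuity on all planes.

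Define $w(x,P)=W(x,x,P)$ by \eqref{W}, near a boundary point. Then $w$ and $\NF w$ vanish over $\bo$. Hence $\partial_nw=0$ there, first for transversal $P$ and then for all $P$. In particular $x+w\in M$ for $x\in M$ near $\bo$, and
\[
\DF w=F(\partial)f+O(w,\NF w,f).
\]
Suppose that $f=(x^n)^jf_j$ and $w=(x^n)^{j+1}w_j$ with smooth $f_j$, $w_j$. We have just seen this for $j=1$. Comparing the coefficients of $(x^n)^{j-1}$, we get
\[
(j+1)\,p(\d x^n)w_j=F(\d x^n)f_j\quad\text{over }\bo.
\]
By Lemma~\ref{symbol}(a), $f_j=\d x^n\otimes v+v\otimes\d x^n$ there. Since $f_{in}=0$, we have $v=0$. Thus $f_j$ and $w_j$ vanish over $\bo$, and we can replace $j$ by $j+1$.

So $f$ and $w$ vanish to infinite order at $\bo$. The plane $P'$ in \eqref{W} is the tangent plane of the displaced leaf, so $\tilde\kappa$ agrees with $\kappa$ to infinite order as well. We extend $(\tilde g,\tilde\kappa)$ by $(g,\kappa)$ outside $M$. Proposition~\ref{pr_2}, with the barrier $\phi_0$, gives an equivalence that fixes $\bo$ near every boundary point.

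\textit{Continuation to the interior.} If $\Psi$ is an equivalence near an interior point $x$, then $\tilde\kappa(G_{\Psi(x)})=\kappa(G_x)$. By Definition~\ref{def}(b), this relation determines each of $x$ and $\Psi(x)$ from the other. Therefore the equivalences found above, and all equivalences between open subsets of $\Mi$, glue to one injective equivalence $\Psi:U\to M$. Here $U\supset\bo$ is open in $M$.

Suppose that $D=M\setminus U$ is nonempty, and take $x_0$ and $\phi$ from Lemma~\ref{barrier}. Then $\Psi$ is defined on the side $\phi>0$ of a neighborhood of $x_0$. Its first derivatives are bounded there, and as an isometry it satisfies
\[
\partial^2\Psi=\d\Psi\circ\mathcal C_g-\mathcal C_{\tilde g}(\d\Psi,\d\Psi).
\]
So all its derivatives are bounded, and it extends from that side to a diffeomorphism $\Psi_1$ near $x_0$. The point $\Psi_1(x_0)$ is interior, because $\Psi$ is injective and maps a thin collar of $\bo$ onto a neighborhood of $\bo$. Proposition~\ref{pr_2}, applied to $\Psi_1^*\tilde g$ and $\tilde\kappa\circ\d\Psi_1$, shows that $x_0\in U$. This is a contradiction.

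Thus $U=M$. The image of $\Psi$ is open and closed, so $\Psi$ is a diffeomorphism. This proves Theorem~\ref{thm_1}.

\begin{proof}[Proof of Lemma~\ref{barrier}]
If $n\ge4$, we maximize over $D$ the function in Definition~\ref{def}(c).

Let $n=3$. The set $Z^\circ=\kappa(G|_{\Mi})$ is connected. For $z\in Z^\circ$, the surface $\Sigma_z$ depends smoothly on $z$ and divides the ball $M$ into two closed sides $M_z^\pm$, labeled by its orientation. Consider the set of $z\in Z^\circ$ with $D\cap M_z^+=\emptyset$. It is open, and it is not all of $Z^\circ$. It is nonempty: by Definition~\ref{def}(a), the leaves near a plane tangent to $\bo$ are small, and for one of the two orientations $M_z^+$ is the small side. At a boundary point $z$ of this set in $Z^\circ$, we have $D\subset M_z^-$, and $D_0=D\cap\Sigma_z$ is nonempty.

The surface $\Sigma_z$ is connected and has boundary, so it carries a function $\rho$ without critical points. Normalize it by $\max_{D_0}\rho=0$. Set $v=e^{\lambda\rho}-1$, with $\lambda$ so large that $\Delta v>0$. Let $(y,t)$ be Fermi coordinates along $\Sigma_z$ in a compact neighborhood of $D_0$, with $t\le0$ on $D$. Let $t+\eps v(y)$ attain its maximum $c_\eps\ge0$ over the part of $D$ in this neighborhood at $(y_\eps,t_\eps)$. Then
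\[
0\le-t_\eps\le\eps v(y_\eps).
\]
As $\eps\to0+$, these points approach $D_0$, where $v\le0$. Hence $v(y_\eps)\to0$ and $t_\eps=o(\eps)$.

The level surface through $(y_\eps,t_\eps)$ is the graph $t=c_\eps-\eps v(y)$. Up to an error of order $\eps^2$, its mean curvature in the direction of increasing $t$ at that point is
\[
\mathcal J(c_\eps-\eps v)(y_\eps)=-\eps\Delta v(y_\eps)+o(\eps).
\]
This is negative for small $\eps$. So the Hessian of $t+\eps v-c_\eps$ has positive trace on the tangent plane of that level surface. As noted before Proposition~\ref{pr_1}, an exponential of this function gives a barrier.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_2}}
Let $f$ be smooth and supported in $\Mi$. Differentiating the first variation formula for the area with respect to the metric, we see that the derivative of $Rf$ along a Jacobi field $J$ on $\Sigma$ is
\begin{equation}\label{dR}
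\partial_JRf=\int_\Sigma\langle\mathcal Ef,J\rangle\,\d A.
\end{equation}

\begin{lemma}\label{inj}
If \eqref{dR} vanishes for all $\Sigma=\Sigma_z$ and all Jacobi fields $J$, then $f=dv$ with a smooth $v$ that vanishes near $\bo$.
\end{lemma}

\begin{proof}
Solve $\mathcal Jw=\mathcal Ef$, $w|_{\Gamma_z}=0$ on each $\Sigma_z$. This defines a smooth function $w$ on $G$. By Green's formula, $w$ has zero Cauchy data on $\Gamma_z$. Take a collar of $\bo$ in which $f=0$ and $\phi_0$ is strictly 2-convex. By the maximum principle, each component of the intersection of $\Sigma_z$ with this collar reaches $\Gamma_z$. Unique continuation for $\mathcal J$ then gives $w=0$ over the collar.

Set $v=\frac n{n-2}\int w\,\d P$. By diffeomorphism invariance, the pair $w-\Pi^\perp v$, $f+2dv$ also solves the linearized equation. It satisfies \eqref{sys} by \eqref{av}, and its support projects to a compact subset of $\Mi$. By Lemma~\ref{barrier} and Proposition~\ref{pr_1}, that subset is empty. So $f=d(-2v)$.
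\end{proof}

\textit{The family.} Fix a compact domain $M_1\subset\Mi$ with $K$ in its interior, and a compact domain $Z_0\subset Z^\circ=\kappa(G|_{\Mi})$ with $\kappa(G|_{M_1})$ in its interior. Let $V_1,V_2,\dots$ be vector fields on $\bo$ whose span is dense in the $C^\infty$ topology. Set
\[
S_L=Z_0\times\{t\in\R^L;\ |t|\le\eps_L\},\qquad \Gamma_s=\exp\Big(\sum t_jV_j\Big)\Gamma_z,\quad s=(z,t).
\]
Let $\Sigma_s$ be the minimal surface spanning $\Gamma_s$. Each $\eta\in T_sS_L$ defines a Jacobi field $J_\eta$ on $\Sigma_s$. We claim that for $L$ large and $\eps_L$ small, and for all points $x\neq y$ of $\Sigma_s$ in a neighborhood of $M_1$,
\begin{enumerate}
\item[(i)] $J_\eta(x)$ and $J_\eta(y)$ can be prescribed arbitrarily;
\item[(ii)] the 2-jet of $J_\eta$ at $x$ can be prescribed arbitrarily, subject only to $\mathcal JJ_\eta(x)=0$.
\end{enumerate}
Consider first all Jacobi fields on $\Sigma_z$. Suppose that they are annihilated by a distribution $T$, either of order $0$ and supported in $\{x,y\}$, or of order at most $2$ and supported in $\{x\}$. The solution of $\mathcal Ju=T$, $u|_{\Gamma_z}=0$ has zero Cauchy data. By unique continuation, it is supported in the same finite set. If $u\neq0$, the order of $T$ is that of $u$ plus two. So $T=0$ in the first case, and $T=\mathcal J(c\,\delta_x)$ in the second. This proves (i) and (ii) for the space of all Jacobi fields.

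By transversality, the normal parts of the $V_j$ span a dense set of boundary values. Conditions (i) and (ii) are open, and (ii) implies (i) for $y$ near $x$, locally uniformly. The claim follows by compactness. Write $S=S_L$ for now.

\textit{The normal operators.} By (i), $S_x=\{s;\ x\in\Sigma_s\}$ is a submanifold. Consider an operator
\[
Tu(x)=\int_{S_x}\int_{\Sigma_s}a(x,s,y)\,u(y)\,\d A(y)\,\d\mu_x(s)
\]
near $M_1$. Here $a$ is smooth and compactly supported in the interior of $S$, and the positive densities $\d\mu_x$ are defined by $\d\mu_x(s)\,\d\mathrm{vol}(x)=\d A(x)\,\d s$. By (i), the map $(x,s,y)\mapsto(x,y)$ is a submersion for $x\neq y$. So the kernel of $T$ is smooth off the diagonal.

Near the diagonal, we use a partition of unity and write $\Sigma_s$ as a graph
\[
y=x+\big(t,\,\omega(x,s,t)t\big),\quad t\in\R^2,
\]
where $\omega$ is an $(n-2)\times2$ matrix and $\omega(x,s,0)$ is the slope at $x$. By (ii), for small $t$ we can use $\omega$ as part of the coordinates on $S_x$. After integrating out the other coordinates, we find that $T$ has the full symbol
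\[
\iint b(x,\omega,t)\,e^{it\cdot(\xi'+\omega^T\xi'')}\,\d\omega\,\d t,\qquad\xi=(\xi',\xi'')\in\R^2\times\R^{n-2},
\]
with $b$ smooth and compactly supported. This decays rapidly for $|\xi'|\gg|\xi''|$, and stationary phase applies elsewhere. Hence $T$ is a classical pseudodifferential operator of order $-2$. Its principal symbol is the integral of $a(x,s,x)$, with a positive density, over those $s\in S_x$ for which $\xi$ is conormal to $\Sigma_s$. For $n=3$ the full expansion is
\begin{equation}\label{exp}
\frac{4\pi^2}{\xi_3^2}\sum_\alpha\frac1{\alpha!}\Big(\frac i{\xi_3}\Big)^{|\alpha|}\partial_\omega^\alpha\partial_t^\alpha b(x,-\xi'/\xi_3,0).
\end{equation}
In particular, $T$ then has order $-4$ if $a$ vanishes to second order at $y=x$.

Let $R_au(s)=\int_{\Sigma_s}a(s,y)u(y)\,\d A$ be a weighted transform with a compactly supported weight. Since $R_a^*R_a$ has order $-2$, we have $R_a:H^{-1}\to L^2$ and $R_a^*:L^2\to H^1$. Differentiating under the integrals, we get
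\begin{equation}\label{map}
R_a:H^{j-1}\to H^j,\qquad R_a^*:H^j\to H^{j+1},\qquad j=0,1,2,\dots
\end{equation}
Conditions (i) and (ii) persist on a slightly larger family, and $Rf=Rf^s$. So \eqref{map} proves the first inequality in \eqref{sharp}.

Choose a smooth $\chi\ge0$, supported in the interior of $S$ and positive on $\kappa(G|_{M_1})\times\{0\}$. Set $N_0=R^*\chi R$. Suppose that its principal symbol at $(x,\xi)$, $x\in M_1$, annihilates a tensor $f$ with $f\xi=0$. Then $f$ has zero trace on every plane in $\xi^\perp$. If $n\ge4$, this gives $f=0$, and we set $N_1=0$. If $n=3$, it gives only $\tr f=0$, and we need a second operator.

Let $n=3$. Given a constant symmetric matrix $H$ and a constant vector $e$, let $H^\circ$ be the trace free part of $H|_{T_x\Sigma_s}$. By (ii), we can choose $\eta(x,s)\in T_sS$ smoothly so that $J_\eta$ vanishes to second order at $x$, with Hessian $H^\circ\otimes\Pi^\perp e$. Set
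\[
N_1f(x)=\int_{S_x}\chi(s)\,\partial_{\eta(x,s)}Rf(s)\,\d\mu_x(s).
\]
We let $H$ and $e$ run over bases, so $N_1$ is vector valued. By \eqref{dR} and \eqref{exp}, it has order $-3$.

We compute its principal symbol at $\xi=e_3$, in coordinates orthonormal at $x$, on a tensor $f\ne0$ with $fe_3=0$ and $\tr f=0$. The symbol is bilinear in $(H,e)$, so we may take $H=\bar f$ and $e=e_3$. By \eqref{F3}, $e_3\cdot F(e_3)f$ equals $\frac12f(\omega,\omega)$ up to terms of third order in the slope $\omega$. Thus the only nonzero terms of \eqref{exp} with $|\alpha|=2$ are those in which all derivatives fall on $\frac14f(\omega,\omega)\bar f(t,t)$. Their sum is a nonzero multiple of $|f|^2$, and all surfaces conormal to $e_3$ contribute with the same sign.

Let $\delta$ be the divergence. We have shown that in all dimensions the system $(N_0,N_1,\delta)$ has an injective principal symbol over $M_1$. Hence, for $u$ supported in a fixed compact subset of the interior of $M_1$,
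\[
\|u\|_{L^2}\le C\big(\|N_0u\|_{H^2(M_1)}+\|N_1u\|_{H^3(M_1)}+\|\delta u\|_{H^{-1}}+\|u\|_{H^{-1}}\big),
\]
and $u$ is smooth if $N_0u$, $N_1u$ and $\delta u$ are. Since $J_\eta(x)=0$, the field $\eta$ is tangent to $S_x$. Integration by parts on $S_x$ gives $N_1=R_a^*R$ for some weight $a$. By \eqref{map},
\begin{equation}\label{par}
\|u\|_{L^2}\le C\big(\|Ru\|_{H^\sigma(S)}+\|\delta u\|_{H^{-1}}+\|u\|_{H^{-1}}\big).
\end{equation}

\textit{Korn's inequality.} We cannot get the theorem by setting $u=f^s$ in \eqref{par}, because the zero extension of $f^s$ has a divergence on $\partial K$. Here we argue as in \cite{S}. Korn's inequality $\|v\|_{H^1}\le C(\|dv\|_{L^2}+\|v\|_{L^2})$ holds on $M\setminus K$, see \cite[Corollary~5.12.3]{Taylor}. A Killing field on this connected set that vanishes on $\bo$ is zero. By compactness,
\begin{equation}\label{Korn}
\|v\|_{H^1(M\setminus K)}\le C\|dv\|_{L^2(M\setminus K)}\quad\text{if }v|_{\bo}=0.
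\end{equation}

Given $f\in L^2(K)$, solve $\delta dv=\delta f$ with $v\in H^1_0(M)$. Let $\beta$ be a cutoff supported in the interior of $M_1$ and equal to $1$ near $K$. Set $u=f-d(\beta v)$. Then $Ru=Rf$. Since $\delta dv=0$ off $K$, interior regularity shows that $\delta u=\delta d((1-\beta)v)$ is smooth and depends continuously on $f$ in every $C^k$ norm. So the last two terms in \eqref{par} are bounded by $\|\mathcal Tf\|$ with a compact operator $\mathcal T$.

In $M\setminus K$ we have $d(\beta v)=-u$. By \eqref{Korn}, the restriction of $\beta v$ to $M\setminus K$ has an extension $v_1\in H^1(M)$ with $\|v_1\|_{H^1}\le C\|u\|_{L^2}$. Now $\beta v-v_1\in H^1_0(K)$, and $f-d(\beta v-v_1)=u+dv_1$. Therefore
\begin{equation}\label{fred}
\|f^s\|_{L^2(K)}\le C\|u\|_{L^2}\le C\big(\|Rf\|_{H^\sigma(S)}+\|\mathcal Tf\|\big).
\end{equation}

\textit{The kernel.} By \eqref{fred}, the tensors $f=f^s$ with $Rf=0$ on $S_L$ form a finite dimensional space $\mathcal K$. For $f\in\mathcal K$, the corresponding $u$ is smooth. Suppose that $\partial_{t_j}Ru(z,0)=0$ for all $z\in Z_0$ and all $j\ge1$. By density, Lemma~\ref{inj} applies to $u$. So $f=dv_2$, where $v_2\in H^1(M)$ vanishes near $\bo$. By \eqref{Korn}, $v_2=0$ outside $K$, and hence $f=0$.

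Since $\dim\mathcal K<\infty$, the conditions with $j\le L'$ already force $f=0$, for some $L'\ge L$. Let $S$ now be the disjoint union of $S_L$ and $S_{L'}$. Then \eqref{fred} still holds, and $R$ is injective on solenoidal tensors. The usual compactness argument removes the last term in \eqref{fred}. This proves Theorem~\ref{thm_2}.

\begin{remark}\label{rem}
Let $n=3$, and let $f_\lambda=e^{i\lambda x^3}a$. Here $a\ne0$ is smooth, supported in the interior of $K$, trace free, and $a\nabla x^3=0$. Then $\delta f_\lambda\to0$ in $H^{-1}$, so $\|f^s_\lambda\|_{L^2}\to\|a\|_{L^2}$ as $\lambda\to\infty$. The function $\tr_\Sigma a=-a(\nu,\nu)$ is a smooth linear combination of the components of $\Pi\nabla x^3$. One integration by parts on $\Sigma_s$ therefore gives $Rf_\lambda=\lambda^{-1}R_be^{i\lambda x^3}$ for some weight $b$. By \eqref{map}, $Rf_\lambda$ is bounded in $H^2(S)$ and tends to $0$ in $H^1(S)$. So \eqref{sharp} fails for every $\sigma<2$.
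\end{remark}

\subsection{Proof of Corollary~\ref{cor_1}}
Identify $M$ with a Euclidean ball. Choose concentric closed balls with $K\Subset K'\Subset K''\Subset M$, and take $S$ from Theorem~\ref{thm_2} for $K''$.

The Dirichlet problem for $\delta d$ is invertible in H\"older spaces. As in \cite{CDS}, the implicit function theorem gives $\psi=\mathrm{Id}+v$, with $v|_{\bo}=0$, so that $f=\psi^*\tilde g-g$ satisfies $\delta f=0$ in $M$. Both $v$ and $f$ are small in $C^{l-4}$ when $\eps$ is small. Set $\alpha=\|A_{\tilde g}-A_g\|_{L^\infty(S)}$, and note that $A_{g+f}=A_{\tilde g}$. The minimal surface of $g+f$ spanning $\Gamma_s$ is a graph over $\Sigma_s$ with $C^2$ norm at most $C\|f\|_{C^4}$. Since $\Sigma_s$ is stationary,
\begin{equation}\label{quad}
\|Rf\|_{L^\infty(S)}\le\alpha+C\|f\|_{C^4}^2.
\end{equation}

Outside $K'$ we have $f=\psi^*g-g$, so $|f-2dv|\le C(|v|+|\partial v|)^2$ there. Apply \eqref{Korn} with $K'$ in place of $K$, and absorb the quadratic term. This gives $\|v\|_{H^1(M\setminus K')}\le C\|f\|_{L^2}$.

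Let $\beta$ be a cutoff that vanishes near $K'$ and equals $1$ near the closure of $M\setminus K''$. With a second cutoff, we split
\[
f-2d(\beta v)=f_0+f_1,\qquad\operatorname{supp}f_0\subset K'',\qquad\|f_1\|_{L^\infty}\le C\|v\|^2_{C^1(M\setminus K')}.
\]
Since $f$ is orthogonal to $dH^1_0(M)$, Theorem~\ref{thm_2} yields
\[
\|f\|_{L^2}\le\|f_0^s\|_{L^2(K'')}+\|f_1\|_{L^2}\le C\|Rf_0\|_{H^2(S)}+\|f_1\|_{L^2}.
\]
Fix $\vartheta<1$ with $\vartheta^2>\max(\mu,1/2)$. If $l$ is large enough, interpolation gives
\[
\|Rf_0\|_{H^2(S)}\le C\|Rf_0\|^\vartheta_{L^\infty(S)},\qquad\|f\|_{C^4}+\|v\|_{C^1(M\setminus K')}\le C\|f\|_{L^2}^\vartheta.
\]
We have $Rf_0=Rf-Rf_1$. Together with \eqref{quad}, this shows that
\[
\|f\|_{L^2}\le C\alpha^\vartheta+C\|f\|_{L^2}^{2\vartheta^2}.
\]
For small $\eps$ the last term is absorbed. Hence $\|f\|_{C^2}\le C\alpha^{\vartheta^2}\le C\alpha^\mu$, which proves the corollary.

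\end{document}
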